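\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newenvironment{algbox}{\par\medskip\noindent\begin{minipage}{\textwidth}\hrule\medskip}{\medskip\hrule\end{minipage}\par\medskip}

\title{Reducibility at the Exact Threshold:\\ Optimality of Approximate Message Passing from Planted Vectors}
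\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Average-case reductions usually locate a computational barrier up to logarithmic or polynomial factors. Statistical physics predicts much more. For rank-one matrix estimation with any prior, it says that the smallest error achievable in polynomial time is exactly that of approximate message passing (AMP).

We prove this prediction by reduction, for every bounded prior and every signal-to-noise ratio, and against all polynomial-time estimators. Our hardness assumption contains no threshold constant. It states that a slightly noisy planted vector with independent coordinates cannot be detected in a random subspace of linear dimension, even when the law of each coordinate is leaked. The result covers the regimes where AMP achieves a nontrivial but statistically suboptimal error. It also gives the conjectured constant $1/e$ for recovering a planted submatrix of small linear size.

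We introduce two techniques. The first deconvolves a Wishart matrix of linear rank from the GOE, up to exponentially small total variation and all the way to the spectral threshold. The second runs the Gaussian conditioning analysis of AMP in reverse, turning leaked information about the signal into part of the observed matrix.
\end{abstract}

\part{Summary of Results}

\section{Introduction}

Many high-dimensional inference problems appear to need more signal to be solved efficiently than to be solved at all. The evidence for these gaps is of two kinds.
\begin{enumerate}
\item \textbf{Lower bounds for restricted algorithms.} These can be extremely precise. They apply to one class at a time, such as first-order methods or low-degree polynomials.
\item \textbf{Average-case reductions.} These apply to every efficient algorithm. Following \cite{BR13}, Brennan and Bresler \cite{BB20} showed that allowing leakage about a planted clique connects many differently structured problems.
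\end{enumerate}
The reductions of \cite{BB20} have two limits. They lose polylogarithmic factors, so they cannot see gaps of constant size. They also pass through testing against pure noise, so they say little when testing is easy and the issue is how accurately one can estimate. The phase diagrams of statistical physics \cite{LKZ17} consist largely of such statements. They predict, constant included, the best error that an efficient algorithm can reach.

\begin{question}
Can a reduction from a coarse hardness assumption determine the exact optimal error of polynomial-time estimation?
\end{question}

\subsection{Overview}

We answer yes for the spiked Wigner model with an arbitrary bounded prior. The reduction has two stages:
$$\text{planted vector with leakage}\ \longrightarrow\ \text{centered spiked Wigner}\ \longrightarrow\ \text{estimation beyond AMP}.$$
The first stage converts a problem with polynomial slack into one arbitrarily close to its spectral threshold. The second converts a problem in which nothing should be recoverable into one in which a prescribed amount is.

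Section \ref{sec:conj} states the assumption and Section \ref{sec:results} states the results. Part II develops the two stages, and Part III combines them. The result is conditional, and we do not know how to derive our assumption from the planted clique conjecture.

\section{Planted Vectors and Secret Leakage}\label{sec:conj}

In the planted vector problem, one sees a Gaussian basis of an $N$-dimensional subspace of $\R^n$ and must decide whether the subspace contains a non-Gaussian vector. Read row by row, this is non-Gaussian component analysis with $n$ samples in dimension $N$. In the spirit of \cite{BB20}, we leak side information about each coordinate.

\begin{definition}[Planted Vector with Leakage]
A law $\mathcal{Q}$ of a pair of real variables $(\xi,h)$ is \emph{admissible} if $\E[\xi\mid h]=0$, $\E[\xi^2\mid h]=1$ and all moments of $\xi$ are finite. In $\textsc{pv}_{\mathcal Q}(n,N)$, the pairs $(\xi_i,h_i)$ are i.i.d.\ from $\mathcal Q$. We observe $h\in\R^n$ and a matrix $R\in\R^{n\times N}$ with rows
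$$H_0:\ R_i=g_i,\qquad\qquad H_1:\ R_i=\xi_i'\,\theta+(I-\theta\theta^\top)g_i,\quad \xi'_i=\sqrt{1-\tfrac1n}\,\xi_i+\tfrac1{\sqrt n}\,e_i .$$
Here $g_i\sim\N(0,I_N)$, $e_i\sim\N(0,1)$ and the uniformly random unit vector $\theta$ are independent of each other and of the pairs.
\end{definition}

\begin{conjecture}[\textsc{pv} Conjecture]\label{conj}
For every admissible $\mathcal Q$ and every $\delta\in(0,1)$, if a randomized polynomial-time test for $\textsc{pv}_{\mathcal Q}(n,\lfloor\delta n\rfloor)$ accepts with probability $o(1)$ under $H_0$, then it also does so under $H_1$.
\end{conjecture}

Without leakage this is a much-studied problem, with statistical query \cite{DKS17}, low-degree \cite{MW21} and sum of squares \cite{GJJPR20} lower bounds. Some noise is necessary, because lattice methods solve the noiseless problem for discrete $\xi$ \cite{ZSWB22,DK22}. Those methods need exponentially small noise, whereas ours is $n^{-1/2}$.

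\paragraph{Evidence with Leakage.} Let $\mathrm{He}_k$ be the orthonormal Hermite polynomials and put $b_k=(1-1/n)^k\,\E\big[\E[\mathrm{He}_k(\xi)\mid h]^2\big]$. Project the likelihood ratio onto functions of degree at most $d$ in $R$, with arbitrary dependence on $h$. The squared norm of the projection is
$$\sum_{k_1+\dots+k_n\le d}\E\ip{\theta}{\theta'}^{k_1+\dots+k_n}\prod_{i=1}^n b_{k_i},$$
where $\theta'$ is an independent copy of $\theta$. Admissibility gives $b_1=b_2=0$, so the terms with $j$ nonzero indices total $O(n^jN^{-3j/2})$. For fixed $d$, the norm therefore tends to $1$ as soon as $N\gg n^{2/3}$. The conjecture asks for hardness only at $N=\Theta(n)$.

\section{Problems and Statistical-Computational Gaps}\label{sec:results}

\subsection{Rank-One Matrix Estimation}

Fix $\lambda>0$ and a prior $\pi$ supported on $[-B,B]$. In the spiked Wigner model we observe
\begin{equation}\label{eq:model}
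Y=\frac{\lambda}{\sqrt n}\,xx^\top+W,\qquad x\sim\pi^{\otimes n},\quad W\sim\mathrm{GOE}(n).
\end{equation}
The entries of $W$ have variance $1$ off the diagonal and $2$ on it. For a scalar $X\sim\pi$ and $h=\gamma X+\sqrt\gamma\,\N(0,1)$, let $m_\gamma(h)$ and $v_\gamma(h)$ be the posterior mean and variance of $X$. Define
$$q(\gamma)=\E\, m_\gamma(h)^2,\qquad \gamma_\alg=\inf\{\gamma>0:\lambda^2q(\gamma)<\gamma\},\qquad q_\alg=q(\gamma_\alg).$$
The map $\gamma\mapsto\lambda^2q(\gamma)$ is the state evolution of Bayes AMP, and $\gamma_\alg$ is where it first falls below the diagonal. The Bayes-optimal estimator is governed by a possibly larger fixed point \cite{LM19}. It is conjectured that no efficient algorithm gets past $\gamma_\alg$ \cite{LKZ17}.

\begin{theorem}[Optimality of AMP]\label{thm:main}
Assume Conjecture \ref{conj}. Fix $\pi$, $\lambda$ and $\epsilon>0$. Every randomized polynomial-time algorithm that outputs a matrix $\hat S(Y)$ with $\|\hat S\|_F\le1$ satisfies
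$$\P\big[x^\top\hat Sx\ge(q_\alg+\epsilon)\,n\big]\to0 .$$
Consequently, all polynomial-time estimators $\hat x(Y)$ and $\hat M(Y)$ satisfy
$$\liminf_{n\to\infty}\frac{\E\|\hat x-x\|^2}{n}\ge\E X^2-q_\alg,\qquad\liminf_{n\to\infty}\frac{\E\|\hat M-xx^\top\|_F^2}{n^2}\ge(\E X^2)^2-q_\alg^2 .$$
\end{theorem}

AMP attains these bounds \cite{BM11,MV21}, apart from degenerate $\lambda$ at which state evolution is tangent to the diagonal. When $\E X=0$, it uses a spectral initialization and recovers $x$ up to sign. Outside the degenerate cases, Theorem \ref{thm:main} therefore identifies the whole polynomial-time error curve.

The optimality of AMP was proved among first-order methods in \cite{CMW20}, and among constant-degree polynomials by Montanari and Wein \cite{MW25}. Sharp low-degree thresholds for weak recovery appear in \cite{SW25}. The works \cite{DHSS25,Li26} deduce hardness of recovery in block models and planted submatrices from versions of the low-degree conjecture. Theorem \ref{thm:main} applies to all efficient algorithms and determines the error at nontrivial fixed points. We know of no earlier reduction that does this.

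\subsection{Planted Submatrix Recovery}

For $\pi=\mathrm{Bern}(\rho)$, the matrix $Y$ has a principal submatrix of size about $k=\rho n$ with mean $\mu=\lambda/\sqrt n$. Detection is easy by summing the entries. The recovery conjecture discussed in \cite{BB20,BJ23} places the barrier for finding the submatrix at $\mu^2k^2/n=\lambda^2\rho^2\asymp1$. Message passing suggests that the constant is $1/e$ \cite{DM15}.

\begin{corollary}[Lower Bounds for Planted Submatrix Recovery]\label{cor:sub}
Assume Conjecture \ref{conj}, and let $\lambda^2\rho^2<(1-\rho)/e$. Then the squared cosine between $x$ and any polynomial-time estimate is at most $e\rho/(1-\rho)+o(1)$, with probability $1-o(1)$.
\end{corollary}

A constant vector already achieves squared cosine $\rho$. As $\rho\to0$, accurate recovery is statistically possible far below this threshold \cite{LM19}.

\section{Technical Overview}

\subsection{Deconvolving the Decoys}

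Under $H_1$ we have $RR^\top=\xi'\xi'^\top+GG^\top$, where $G$ has $N-1$ Gaussian columns independent of $\xi'$. The first term is the spike we want. The second is a sum of decoy spikes, each as strong as the true one. We add an independent matrix $H_0$ whose law is chosen so that $H_0$ and the decoys together form a GOE matrix.

By Cram\'er's theorem, no probability law does this exactly. A signed measure does, and a duality for characteristic polynomials gives a formula for it. We show that below the spectral threshold this measure is exponentially close to a marginal of a log-concave law.

The closest earlier idea is the quiet planting of Bandeira, Kunisky and Wein \cite{BKW20}, who use a subspace as the top eigenspace of a GOE matrix. We need the exact spiked law, with unequal variances across coordinates.

\subsection{Reversing the AMP Analysis}

Given side information $h$, write $x=m+c$ with $m=\E[x\mid h]$. The first stage supplies the spike $cc^\top$, but \eqref{eq:model} also contains $mc^\top+cm^\top$. Producing these terms requires a new observation of $x$. That observation changes $m$, which calls for another observation, and so on.

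This cascade is state evolution, and it converges geometrically at a stable fixed point. We split $h$ into $O(\log n)$ increments and use each one to build one row and column of $Y$ in an adaptive basis. This reverses the conditioning argument of Bolthausen \cite{Bol14} and Bayati and Montanari \cite{BM11}. The resulting matrix has an error of squared Frobenius norm $O(\log n)$, which we absorb by trying polynomially many fresh noise matrices.

The two stages fit because the fixed point is stable precisely when $\lambda^2\E v^2<1$. This is also the spectral threshold of the centered problem.

\section{Further Directions and Open Problems}

\paragraph{Weaker Assumptions.} Does Conjecture \ref{conj} follow from its version without leakage, its version with constant noise, or a planted clique conjecture?

\paragraph{Other Models.} We treat only rank-one signals in additive Gaussian noise. Higher rank, generalized linear models and sparse block models are natural next targets.

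\part{Average-Case Reduction Techniques}

\section{Preliminaries}

As in \cite{BB20}, algorithms may sample Gaussians and evaluate explicit real expressions. These include $m_\gamma$, $v_\gamma$ and $q$, which are elementary sums or one-dimensional integrals when $\pi$ has finite support. Theorem \ref{thm:main} is trivial for a point mass, so we assume $\mathrm{Var}(X)>0$. The function $q$ is $C^1$ on $[0,\infty)$, and $q'(\gamma)=\E\, v_\gamma(h)^2$ \cite{GWSV11}.

\begin{fact}\label{fact}
Let $Z$ be a standard Gaussian vector in a Euclidean space.
\begin{enumerate}
\item For every event $\mathcal E$ and vector $u$, $\P[Z\in\mathcal E]\ge\P[Z+u\in\mathcal E]^2e^{-\|u\|^2}$.
\item If $f$ is $L$-Lipschitz, then $\E e^{f(Z)}\le e^{\E f(Z)+L^2/2}$ and $\P[f(Z)>\E f(Z)+t]\le e^{-t^2/2L^2}$.
\item Suppose $U$ is $C^1$ and $\nabla U$ takes values in a compact convex set $K$. Let $Z'$ have density proportional to $e^U$ relative to $Z$. Then $Z$ and $Z'$ can be coupled so that $Z'-Z\in K$.
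\end{enumerate}
\end{fact}

The first item is Cauchy--Schwarz and the second is Gaussian concentration. For the third, F\"ollmer's construction \cite{Leh13} realizes $Z'$ as the time-one value of a Brownian motion with drift $P_{1-t}(e^U\nabla U)/P_{1-t}e^U$, where $P_t$ is the heat semigroup. This drift is an average of values of $\nabla U$.

\section{Deconvolving Wishart Matrices from the GOE}\label{sec:deconv}

Let $\G$ be the law of $H=W/\sqrt n$. It is the standard Gaussian for the inner product $\frac n2\tr(AB)$.

\begin{theorem}[Wishart Deconvolution]\label{thm:deconv}
For all $\kappa\in(0,1)$ and $b>0$ there are $\delta,c>0$ such that the following holds for large $n$. Let $D=\diag(d_1,\dots,d_n)$ satisfy
$$0<d_i\le b\quad\text{and}\quad\tr D^2\le(1-\kappa)n,$$
and let $1\le p\le\delta n/2$. Let $\nu$ be the law of $\frac1nD^{1/2}GG^\top D^{1/2}$, where $G\sim\N(0,1)^{\otimes n\times2p}$. Then there is a probability law $\mu$ with
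$$d_{\mathrm{TV}}(\mu*\nu,\G)\le e^{-cn}.$$
Given $D$ and $p$, the law $\mu$ can be sampled in polynomial time to within total variation $o(1)$.
\end{theorem}

\subsection{An Exact Signed Solution}

Let $\Lambda_p$ be the law on $\R^p$ with density $C_p^{-1}\prod_{j<l}(s_j-s_l)^4e^{-n\|s\|^2/2}$. Mehta's integral gives
\begin{equation}\label{eq:mehta}
C_p=(2\pi)^{p/2}\,n^{-p/2-p(p-1)}\prod_{j=1}^p\frac{(2j)!}{2}.
\end{equation}
The next identity is a known duality between orthogonal and symplectic ensembles \cite{BH01,Des09}. We include a proof to fix the constants.

\begin{lemma}[Duality]\label{lem:dual}
For every real symmetric $A$ and every $z\in\mathbb C$,
$$\E_{H\sim\G}\det(A+izH)^p=\E_{s\sim\Lambda_p}\prod_{j=1}^p\det(A+zs_jI).$$
\end{lemma}

\begin{proof}
Let $\alpha_k$ be the eigenvalues of $A$ and let $f=\prod_{k,j}(\alpha_k+s_j)$. The Dyson Brownian motions associated with $\G$ and $\Lambda_p$ have generators
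$$L_\alpha=\frac1n\Big(\sum_k\partial_{\alpha_k}^2+\sum_{k\ne l}\frac{\partial_{\alpha_k}}{\alpha_k-\alpha_l}\Big),\qquad L_s=\frac1n\Big(\frac12\sum_j\partial_{s_j}^2+2\sum_{j\ne l}\frac{\partial_{s_j}}{s_j-s_l}\Big).$$
They commute and lower the degree of symmetric polynomials. The two sides of the identity are $e^{-z^2L_\alpha}f$ and $e^{z^2L_s}f$ evaluated at $s=0$. Put
$$y_{kj}=\frac1{\alpha_k+s_j},\qquad P=\sum_k\sum_{j\ne l}y_{kj}y_{kl},\qquad Q=\sum_j\sum_{k\ne l}y_{kj}y_{lj}.$$
Symmetrizing the first-order terms gives $nL_\alpha f=(P-Q/2)f$ and $nL_sf=(Q/2-P)f$. Thus $L_sf=-L_\alpha f$, and the identity follows.
\end{proof}

Define
$$A(H,s)=D^{-1}+sI-H,\qquad F_p(H,s_1,\dots,s_p)=\prod_{j=1}^p\det\big(DA(H,s_j)\big),\qquad\Phi(H)=\E_{s\sim\Lambda_p}F_p(H,s).$$

\begin{lemma}[Signed Deconvolution]\label{lem:signed}
The signed measure $\Phi\,\G$ satisfies $(\Phi\,\G)*\nu=\G$. In particular, $\E F_p=1$ under $\G\otimes\Lambda_p$.
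\end{lemma}

\begin{proof}
By Lemma \ref{lem:dual}, $\Phi(H)=\E_{H'\sim\G}\det(I-D(H+iH'))^p$. Every polynomial $f$ satisfies $\E f(Z+H+iH')=f(Z)$. So for a purely imaginary symmetric $Z$,
$$\int e^{\frac n2\tr(ZH)}\,\Phi(H)\,d\G(H)=e^{\frac n4\tr Z^2}\,\E\,\Phi(H+Z)=e^{\frac n4\tr Z^2}\det(I-DZ)^p.$$
The same transform of $\nu$ is $\det(I-DZ)^{-p}$, and that of $\G$ is $e^{\frac n4\tr Z^2}$.
\end{proof}

\subsection{The Negative Part is Small}

Put $\bar d=\frac1n\tr D$, $\omega_0=\kappa/2b$ and $\tau_0=\kappa^2/16b$. In this subsection, constants depend only on $\kappa$ and $b$. We will show that under the weight $|F_p|$, every $s_j$ lies near $\bar d$, where $A(H,s_j)$ is positive definite.

\begin{lemma}[Spectral Edge]\label{lem:edge}
If $H\sim\G$, then $A(H,\bar d)\succeq3\tau_0I$ with probability at least $1-e^{-n\tau_0^2/4}$.
\end{lemma}

\begin{proof}
Let $g\sim\N(0,I_n)$. On the unit sphere, the increments of $u^\top Hu$ have variance at most that of the increments of $2\ip gu/\sqrt n$. The Sudakov--Fernique inequality and completing the square give
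$$\E\lambda_{\max}(H-D^{-1})\le\E\sup_{\|u\|=1}\Big\{\frac{2\ip gu}{\sqrt n}-u^\top(D^{-1}-\omega_0I)u\Big\}-\omega_0\le\frac1n\sum_k\frac{d_k}{1-\omega_0d_k}-\omega_0.$$
The right side is at most $\bar d+\omega_0\frac{1-\kappa}{1-\kappa/2}-\omega_0\le\bar d-4\tau_0$. Now apply Fact \ref{fact}(2) with $L^2=2/n$.
\end{proof}

For $0<\tau\le\tau_0$, define
$$\varphi(t)=\begin{cases}\log|t|&\text{if }|t|\ge\tau,\\ \log\tau+(t^2-\tau^2)/2\tau^2&\text{if }|t|<\tau.\end{cases}$$
This function is $C^1$, with $|\varphi'|\le1/\tau$ and $\log|t|\le\varphi(t)\le\log|t+i\tau|$. Set
$$U(H,s)=\log\det D+\tr\varphi(A(H,s)).$$

\begin{lemma}[Determinant Bound]\label{lem:det}
There are $\tau\in(0,\tau_0]$ and $c_1>0$ such that, for large $n$ and all real $s$ with $|s-\bar d|\ge\tau_0$,
$$\E_{H\sim\G}\,e^{U(H,s)}\le\exp\big(ns^2/2-c_1n|s-\bar d|+\tau^{-2}\big).$$
\end{lemma}

\begin{proof}
Lemma \ref{lem:dual} with $p=2$ and $z=i$ gives, for every real $s$,
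$$\E\det(DA(H,s))^2=\E_{\sigma\sim\Lambda_2}\prod_{j=1}^2\prod_{k=1}^n\big(1+d_k(s+i\sigma_j)\big).$$
For $|\omega|\le\omega_0$, shift both contours to $\sigma_j=y_j+i(s-\omega)$. The factor $(\sigma_1-\sigma_2)^4$ is unchanged, and the modulus of each Gaussian factor grows by $e^{n(s-\omega)^2/2}$. Since $1+d_k\omega\ge1-\kappa/2$ and $(1-\kappa)/(1-\kappa/2)^2\le1-\kappa^2/4$,
$$\prod_k|1+d_k(\omega+iy)|\le\exp\big(n\bar d\omega+n(1-\kappa^2/4)y^2/2\big).$$
The remaining integral over $y\sim\Lambda_2$ equals $(4/\kappa^2)^3$. Let $u(s)=\frac1n\E\log|\det DA(H,s)|$. By Jensen's inequality,
$$u(s)\le s^2/2+\omega(\bar d-s)+\omega^2/2+O(1/n).$$
Take $\omega=\frac{\tau_0}2\,\mathrm{sign}(s-\bar d)$. This gives
\begin{equation}\label{eq:u}
u(s)\le s^2/2-\tau_0|s-\bar d|/4+O(1/n)\qquad\text{whenever }|s-\bar d|\ge\tau_0/2.
\end{equation}
We also have $u(s)\le\log(1+b|s|+b\,\E\|H\|)$ for every $s$, and $\E\|H\|=O(1)$.

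Let $\mathcal C_\tau$ be the Cauchy law of scale $\tau$, so that $\log|t+i\tau|=\int\log|t+y|\,d\mathcal C_\tau(y)$. Then
$$\tfrac1n\E U(H,s)\le\int u(s+y)\,d\mathcal C_\tau(y).$$
Suppose $|s-\bar d|\ge\tau_0$. On $|y|\le\tau_0/2$ we use \eqref{eq:u}. This range has mass at least $1/2$ for small $\tau$, and $|s+y-\bar d|\ge|s-\bar d|/2$ on it. By the symmetry of $\mathcal C_\tau$, it contributes at most
$$s^2/2-\tau_0|s-\bar d|/16+O(\tau+1/n).$$
On $|y|>\tau_0/2$ the logarithmic bound contributes $O(\tau)|s-\bar d|$. For small $\tau$ and large $n$ we obtain $\frac1n\E U\le s^2/2-c_1|s-\bar d|$ with $c_1=\tau_0/32$.

Finally, the gradient of $U$ in $H$ is $-\frac2n\varphi'(A)$, whose squared norm is at most $2/\tau^2$. Fact \ref{fact}(2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deconv}]
Fix $\tau$ as in Lemma \ref{lem:det}. For $1\le k\le p$, work under $\G\otimes\Lambda_k$. Let $\Omega_k$ be the event that $A(H,s_j)\succeq\tau I$ for all $j\le k$, and set
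$$Z_k=\E\,e^{\sum_jU(H,s_j)},\qquad Z_k^{\rm bad}=\E\big[e^{\sum_jU(H,s_j)}\mathbf 1_{\Omega_k^c}\big],\qquad Z_0=1.$$
These quantities are finite. The weight $e^{\sum_jU}$ dominates $|F_k|$ and equals $F_k$ on $\Omega_k$. Since $\E F_k=1$,
\begin{equation}\label{eq:Z}
Z_k\le1+2Z_k^{\rm bad}.
\end{equation}
Fix any values of at most $p$ shifts $s_j$. The gradient of $\sum_jU(H,s_j)$ has operator norm at most $2p/n\tau\le\delta/\tau$. By Fact \ref{fact}(3), a matrix $H$ drawn from $\G$ tilted by this weight can be coupled with $H^0\sim\G$ so that
\begin{equation}\label{eq:couple}
\|H-H^0\|_{\rm op}\le\delta/\tau.
\end{equation}
We split $Z_k^{\rm bad}$ into two parts.

\emph{All shifts near $\bar d$.} Suppose $|s_j-\bar d|\le\tau_0$ for all $j$, and take $\delta\le\tau\tau_0$. By \eqref{eq:couple} and Lemma \ref{lem:edge}, the event $\Omega_k$ fails with tilted probability at most $e^{-n\tau_0^2/4}$. This part is at most $e^{-n\tau_0^2/4}Z_k$.

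\emph{Some shift far from $\bar d$.} At the cost of a factor $k$, assume that $s_k$ is the farthest, and let $t=|s_k-\bar d|>\tau_0$. We have three bounds.
\begin{itemize}
\item The factors involving $s_k$ satisfy $\prod_{j<k}(s_k-s_j)^4\le(2t)^{4(k-1)}\le e^{4\delta nt}$.
\item By \eqref{eq:mehta}, $C_{k-1}/C_k\le n^{2k}/(2k)!\le(e/\delta)^{\delta n}$.
\item Under the tilt by $s_1,\dots,s_{k-1}$, the coupling \eqref{eq:couple} and Weyl's inequality give $U(H,s_k)\le U(H^0,s_k)+n\delta/\tau^2$.
\end{itemize}
Apply Lemma \ref{lem:det} to $H^0$. Its factor $e^{ns_k^2/2}$ cancels the Gaussian weight of $s_k$. Integrating out the other shifts bounds this part by
$$k\,Z_{k-1}\,(e/\delta)^{\delta n}\,e^{(n\delta+1)/\tau^2}\int_{\tau_0}^\infty2e^{-(c_1-4\delta)nt}\,dt.$$
For small enough $\delta$, this is at most $e^{-\Omega(n)}Z_{k-1}$.

Thus $Z_k^{\rm bad}\le e^{-\Omega(n)}(Z_{k-1}+Z_k)$, uniformly in $k$. Induction using \eqref{eq:Z} gives $Z_k\le2$ for all $k\le p$, and hence $Z_p^{\rm bad}\le e^{-\Omega(n)}$.

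Let $\Omega\supseteq\Omega_p$ be the event that every $A(H,s_j)$ is positive definite. Let $\mu$ be the $H$-marginal of the probability law proportional to $F_p\mathbf 1_\Omega\,d(\G\otimes\Lambda_p)$. Since $\E|F_p|\mathbf 1_{\Omega^c}\le Z_p^{\rm bad}$, the total variation norm of $\mu-\Phi\,\G$ is $e^{-\Omega(n)}$. Lemma \ref{lem:signed} gives the bound on $\mu*\nu$.

For sampling, restrict by symmetry to $s_1<\dots<s_p$. The joint density is then proportional to
$$e^{-n\tr H^2/4-n\|s\|^2/2}\prod_{j<l}(s_l-s_j)^4\prod_j\det\big(I+s_jD-D^{1/2}HD^{1/2}\big)$$
on a convex set, and it is log-concave. Its logarithm is within $\mathrm{poly}(n)$ of the maximum on a ball of constant radius around $H=0$, $s_j=j$. Its mass outside a ball of polynomial radius is negligible. An explicit log-concave density with these properties can be sampled in polynomial time to inverse-polynomial accuracy \cite{LV07}.
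\end{proof}

\subsection{Reducing to Centered Spiked Wigner}

\begin{algbox}
\textbf{Algorithm} \textsc{pv-to-Centered}

\textit{Inputs}: $R\in\R^{n\times N}$, variances $v_1,\dots,v_n>0$ and a signal strength $\lambda_0$
\begin{enumerate}
\item \textit{Pad}: If $N$ is even, append a column of independent $\N(0,1)$ entries to $R$. Let $2p+1$ be the number of columns.
\item \textit{Deconvolve}: Set $D=\lambda_0\diag(v)$ and sample $H_0$ from the law $\mu$ of Theorem \ref{thm:deconv}.
\item \textit{Output}: Return $Y_0=\sqrt n\,\big(H_0+\frac1nD^{1/2}RR^\top D^{1/2}\big)$.
\end{enumerate}
\end{algbox}

\begin{corollary}[Reduction to Centered Spiked Wigner]\label{cor:stage1}
Let $v_i$ be a function of $h_i$. Condition on an $h$ for which $D$ satisfies the hypotheses of Theorem \ref{thm:deconv}, and let $N=\lfloor\delta n\rfloor$. Up to total variation $o(1)$, jointly with the hidden variables,
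$$Y_0=\frac{\lambda_0}{\sqrt n}\,c'c'^\top+W,\qquad W\sim\mathrm{GOE}(n)\text{ independent of }(\xi,c').$$
Under $H_1$, $c'_i=\sqrt{v_i}\,\xi_i'$. Under $H_0$, $c'\sim\N(0,\diag(v))$.
\end{corollary}

\begin{proof}
Under $H_1$, use an orthonormal basis beginning with $\theta$ to write $RR^\top=\xi'\xi'^\top+GG^\top$. The matrix $G$ is standard Gaussian, has $2p$ columns, and is independent of $(\xi,\xi')$. Under $H_0$, split off the first column of $R$ instead. Now apply Theorem \ref{thm:deconv}.
\end{proof}

\section{Turning Leakage into Observations}

We first choose a strictly stable fixed point whose overlap is at most slightly above that of AMP.

\begin{lemma}[Stable Fixed Point]\label{lem:fixed}
For every $\epsilon>0$ there are $\lambda_0>\lambda_1>\lambda$ and $\beta>0$ such that the least nonnegative solution $\bar\gamma$ of $\gamma=\beta+\lambda_1^2q(\gamma)$ satisfies
$$q(\bar\gamma)\le q_\alg+\epsilon\qquad\text{and}\qquad\lambda_0^2\,q'(\bar\gamma)<1.$$
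\end{lemma}

\begin{proof}
Choose $\gamma'$ with $\lambda^2q(\gamma')<\gamma'$ and $q(\gamma')\le q_\alg+\epsilon$. Choose $\lambda_1>\lambda$ so that $f(\gamma)=\gamma-\lambda_1^2q(\gamma)$ is positive at $\gamma'$. Note that $f(0)\le0$. By Sard's theorem, $f$ has a regular value $\beta\in(0,f(\gamma'))$. The first solution $\bar\gamma$ of $f=\beta$ lies below $\gamma'$ and has $f'(\bar\gamma)>0$. Take $\lambda_0$ slightly larger than $\lambda_1$.
\end{proof}

\paragraph{The Schedule.} Fix $r$ with $\lambda_1^2q'(\bar\gamma)<r<1$, and define
$$\gamma_0=0,\qquad\gamma_t=\beta(1-r^t)+\lambda_1^2q(\gamma_{t-1}).$$
This sequence increases and is bounded by $\bar\gamma$, so it converges to $\bar\gamma$. For some $r'<r$ and all large $t$, we have $\bar\gamma-\gamma_t\le\beta r^t+r'(\bar\gamma-\gamma_{t-1})$. Hence $\bar\gamma-\gamma_t=O(r^t)$.

Let $T=O(\log n)$ be the least integer with $nr^T\le\log n$, and redefine $\gamma_T=\bar\gamma$. With the convention $q(\gamma_{-1})=0$, the increments $\Delta_t=\gamma_t-\gamma_{t-1}$ satisfy
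\begin{equation}\label{eq:slack}
\Delta_t\ge\beta(1-r)r^{t-1}+\lambda_1^2\big(q(\gamma_{t-1})-q(\gamma_{t-2})\big),\qquad1\le t\le T.
\end{equation}

\begin{algbox}
\textbf{Algorithm} \textsc{Uncenter}

\textit{Inputs}: Leakage $h\in\R^n$, a symmetric matrix $Y_1$ and the schedule above
\begin{enumerate}
\item \textit{Split the Leakage}: Draw independent $\tilde z_t\sim\N(0,I_n)$ and set
$$g_t=\sqrt{\Delta_t}\,\tilde z_t+\frac{\Delta_t}{\bar\gamma}\Big(h-\sum_{s=1}^T\sqrt{\Delta_s}\,\tilde z_s\Big).$$
Let $m^t=m_{\gamma_t}(g_1+\dots+g_t)$ entrywise, with $m^0=(\E X)\mathbf 1$ and $m^{-1}=0$.
\item \textit{Choose Directions}: For $t=1,\dots,T$, obtain $u_t$ by orthonormalizing $m^{t-1}$ against $u_1,\dots,u_{t-1}$. If $m^{t-1}$ lies in their span, use the first standard basis vector outside it. Let $P_t=I-\sum_{s\le t}u_su_s^\top$.
\item \textit{Degrade}: Let $a_t=\lambda_1\ip{m^{t-1}}{u_t}/\sqrt n$, and reset $a_t$ to $0$ if $a_t^2>\Delta_t$. With fresh $z'_t\sim\N(0,I_n)$, set
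$$y_t=(a_t/\Delta_t)\,g_t+\sqrt{1-a_t^2/\Delta_t}\;z'_t.$$
\item \textit{Assemble}: With fresh $\zeta_t\sim\N(0,1)$, output $\tilde Y=\mathcal L(y,\zeta,Y_1)$, where
$$\mathcal L(y,\zeta,M)=\sum_{t=1}^T\Big[u_t(P_ty_t)^\top+(P_ty_t)u_t^\top+\big(\ip{u_t}{y_t}+\zeta_t\big)u_tu_t^\top\Big]+P_TMP_T.$$
\end{enumerate}
\end{algbox}

\begin{theorem}[Simulation up to Logarithmic Error]\label{thm:sim}
Let $x\sim\pi^{\otimes n}$, $h\sim\N(\bar\gamma x,\bar\gamma I)$ and $c=x-m_{\bar\gamma}(h)$. Let $c'$ satisfy $\E\|c-c'\|^2=O(1)$, and let $Y_1=\frac{\lambda_1}{\sqrt n}c'c'^\top+W'$, where $W'\sim\mathrm{GOE}(n)$ is independent of $(x,h,c')$. Then the output of \textsc{Uncenter} satisfies
$$\tilde Y+E=\frac{\lambda_1}{\sqrt n}\,xx^\top+W^*,$$
where $W^*\sim\mathrm{GOE}(n)$ is independent of $x$, and $\|E\|_F^2/\log n$ is bounded in probability.
\end{theorem}

\begin{proof}
\emph{The noise is exactly GOE.} Comparing means and covariances shows that $g_t=\Delta_tx+\sqrt{\Delta_t}\,z_t$, where the $z_t$ are independent standard Gaussian vectors, independent of $x$. Also $\sum_tg_t=h$. Thus $m^t=\E[x\mid g_1,\dots,g_t]$ and $c=x-m^T$.

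Let $\mathcal F_t$ be generated by $x$ and $(z_s,z'_s,\zeta_s)_{s\le t}$. The quantities $u_t$, $P_t$ and $a_t$ are $\mathcal F_{t-1}$-measurable. We have $y_t=a_tx+w_t$, where
$$w_t=(a_t/\sqrt{\Delta_t})\,z_t+\sqrt{1-a_t^2/\Delta_t}\;z'_t$$
is standard Gaussian given $\mathcal F_{t-1}$. Put $W^*=\mathcal L(w,\zeta,W')$.

We claim that, given $\mathcal F_t$, the sum of the terms of $W^*$ with index greater than $t$, together with $P_TW'P_T$, is a GOE matrix on the range of $P_t$. This is clear for $t=T$. Suppose it holds for $t$. That conditional law depends only on $P_t$, so the sum is independent of $(w_t,\zeta_t)$ given $\mathcal F_{t-1}$. The $t$th term adds an independent Gaussian row and column in direction $u_t$, with variance $2$ on the diagonal. This proves the claim for $t-1$. At $t=0$ it says that $W^*$ is GOE and independent of $x$.

\emph{The error.} Every symmetric $S$ satisfies $\mathcal L((Su_t)_t,0,S)=S$. Apply this to $S=\lambda_1xx^\top/\sqrt n$. By linearity, the identity in the theorem holds with
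$$E=\mathcal L\Big(\big((\tfrac{\lambda_1}{\sqrt n}\ip x{u_t}-a_t)\,x\big)_t,\ 0,\ \tfrac{\lambda_1}{\sqrt n}(xx^\top-c'c'^\top)\Big).$$

We first show that resets are rare. Since $m^{t-2}\perp u_t$, we have $\ip{m^{t-1}}{u_t}^2\le\|m^{t-1}-m^{t-2}\|^2$. The right side is a sum of $n$ i.i.d.\ terms in $[0,4B^2]$. By the martingale property, each has mean $q(\gamma_{t-1})-q(\gamma_{t-2})=O(r^t)$. By \eqref{eq:slack}, a reset requires the sum to exceed its mean by $\Omega(nr^t)$. Chebyshev's inequality bounds this probability by $O(1/nr^t)$. Summing over $t\le T$ gives $O(1/\log n)$.

The summands of $\mathcal L$ are mutually orthogonal. When there is no reset, it follows that
$$\|E\|_F^2\le2\lambda_1^2B^2\sum_{t=1}^T\ip{x-m^{t-1}}{u_t}^2+\frac{\lambda_1^2}{n}\,\|P_T(x-c')\|^2\big(\|x\|+\|c'\|\big)^2.$$
Given $g_1,\dots,g_{t-1}$, the vector $u_t$ is fixed and the coordinates of $x-m^{t-1}$ are independent and centered. So each term of the sum has mean at most $B^2$, and the sum has mean $O(\log n)$.

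For the last term, $P_Tm^{T-1}=0$ gives $P_T(x-c')=P_T(m^T-m^{T-1})+P_T(c-c')$. Moreover,
$$\E\|m^T-m^{T-1}\|^2=n\big(q(\bar\gamma)-q(\gamma_{T-1})\big)=O(\log n).$$
Since $\|x\|+\|c'\|\le3B\sqrt n+\|c-c'\|$, Markov's inequality completes the proof.
\end{proof}

\part{Computational Lower Bounds}

\section{Optimality of Approximate Message Passing}

We turn an estimator that beats AMP into a test for \textsc{pv}. Checking its output against held-out noise is a standard device; see for example \cite{BB20,DHSS25}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a polynomial-time algorithm $\mathcal A$ achieves
\begin{equation}\label{eq:success}
x^\top\hat Sx\ge(q_\alg+3\epsilon)\,n
\end{equation}
with probability at least $p_0>0$ for infinitely many $n$. We may assume that $\hat S$ is symmetric. Choose $\lambda_0,\lambda_1,\beta,\bar\gamma$ by Lemma \ref{lem:fixed}, and put $\lambda_2=\sqrt{\lambda_0^2-\lambda_1^2}$ and $a=\lambda/\lambda_1$.

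\emph{The starting instance.} Let $h$ be the scalar observation of $X$ at level $\bar\gamma$, and let $\mathcal Q$ be the law of $(\xi,h)$ with
$$\xi=\frac{X-m_{\bar\gamma}(h)}{\sqrt{v_{\bar\gamma}(h)}}.$$
The posterior has density at least $e^{-2B|h|-\bar\gamma B^2/2}$ relative to $\pi$. So $v_{\bar\gamma}(h)$ is at least this factor times $\mathrm{Var}(X)$. As $h$ has Gaussian tails, all moments of $\xi$ are finite and $\mathcal Q$ is admissible.

Set $v_i=v_{\bar\gamma}(h_i)$, $b=\lambda_0B^2$ and $\kappa=(1-\lambda_0^2q'(\bar\gamma))/2$. Since $q'(\bar\gamma)=\E v_i^2$, the matrix $D=\lambda_0\diag(v)$ satisfies the hypotheses of Theorem \ref{thm:deconv} with probability $1-o(1)$. Take $\delta<1$ from that theorem, and consider the following test for $\textsc{pv}_{\mathcal Q}(n,\lfloor\delta n\rfloor)$. The constant $K$ is chosen below.

\begin{algbox}
\textbf{Algorithm} \textsc{pv-Test}

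\textit{Inputs}: An instance $(h,R)$ and the estimator $\mathcal A$
\begin{enumerate}
\item \textit{Reduce}: Reject if $\tr D^2>(1-\kappa)n$. Otherwise compute $Y_0$ by \textsc{pv-to-Centered}.
\item \textit{Split}: With a fresh GOE matrix $\tilde W$, set $Y_1=(\lambda_1Y_0+\lambda_2\tilde W)/\lambda_0$ and $Y_2=(\lambda_2Y_0-\lambda_1\tilde W)/\lambda_0$.
\item \textit{Estimate}: Compute $\tilde Y=\textsc{Uncenter}(h,Y_1)$. Run $\mathcal A$ on $a\tilde Y+\sqrt{1-a^2}\,W''$ for $n^K$ independent GOE matrices $W''$.
\item \textit{List}: Let $m=m_{\bar\gamma}(h)$. For each output $\hat S$, list an orthonormal eigenbasis of $\hat S$, and also $\hat Sm/\|\hat Sm\|$ if it is defined.
\item \textit{Verify}: Accept if some listed vector $w$ has $w^\top Y_2w\ge n^{1/4}$.
\end{enumerate}
\end{algbox}

By Corollary \ref{cor:stage1}, at a cost of $o(1)$ we may assume $Y_j=\frac{\lambda_j}{\sqrt n}c'c'^\top+W_j$ for $j=1,2$. Here $W_1$ and $W_2$ are independent GOE matrices, independent of $(h,\xi,c')$.

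\emph{Under $H_1$.} Put $c_i=\sqrt{v_i}\,\xi_i$ and $x=m+c$. Then $(x,h)$ has the law required by Theorem \ref{thm:sim}, and $\E\|c-c'\|^2\le2B^2$. Therefore
$$a(\tilde Y+E)+\sqrt{1-a^2}\,W''$$
is distributed as \eqref{eq:model}, jointly with $x$.

Condition on everything except $W''$ and the coins of $\mathcal A$. Along the given subsequence of $n$, with probability at least $p_0/2$, the conditional probability of \eqref{eq:success} on this input is at least $p_0/2$. Choose $K_0$ so that, for large $n$, with probability at least $1-p_0/4$,
$$\|E\|_F^2\le K_0\log n,\qquad\|c-c'\|^2\le K_0,\qquad\|m\|^2\le(q_\alg+2\epsilon)n.$$
The last bound uses $\|m\|^2/n\to q(\bar\gamma)$. Both events hold with probability at least $p_0/4$. On their intersection, Fact \ref{fact}(1) shows that each actual run in Step 3, which omits $E$, satisfies \eqref{eq:success} with probability at least
$$\frac{p_0^2}{4}\exp\Big(-\frac{a^2\|E\|_F^2}{2(1-a^2)}\Big)\ge n^{1-K}$$
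for a large enough constant $K$. So some run succeeds with conditional probability $1-o(1)$.

For a successful run, $m^\top\hat Sm\le\|m\|^2$ gives $2c^\top\hat Sm+c^\top\hat Sc\ge\epsilon n$. There are two cases.
\begin{itemize}
\item If $c^\top\hat Sm\ge\epsilon n/4$, then $w=\hat Sm/\|\hat Sm\|$ has $\ip wc\ge\epsilon\sqrt n/4B$.
\item Otherwise $c^\top\hat Sc\ge\epsilon n/2$. For an eigenbasis $w_k$, Cauchy--Schwarz and $\|\hat S\|_F\le1$ give $c^\top\hat Sc\le\|c\|\max_k|\ip{w_k}c|$. Since $\|c\|\le2B\sqrt n$, some $w_k$ has $|\ip{w_k}c|\ge\epsilon\sqrt n/4B$.
\end{itemize}
In both cases a listed vector $w$, chosen independently of $W_2$, has $\ip w{c'}^2=\Omega(n)$. Thus $w^\top Y_2w=\Omega(\sqrt n)+\N(0,2)$. The test accepts with probability at least $p_0/4-o(1)$ along the subsequence.

\emph{Under $H_0$.} Fix an $h$ that passes Step 1. If $Y_0$ were pure GOE, then $Y_2$ would be a GOE matrix independent of the list. The test would accept with probability $\eta_n\le\mathrm{poly}(n)\,e^{-\sqrt n/4}$.

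In fact $Y_0=ff^\top/\sqrt n+W$, with $f=\sqrt{\lambda_0}\,c'\sim\N(0,D)$. The event $f^\top Df\le(1-\kappa/2)n$ has probability $1-o(1)$. Let $f'$ be an independent copy of $f$. The likelihood ratio of $Y_0$ relative to the GOE, with $f$ restricted to this event, has second moment at most
$$\E\Big[\mathbf 1\{f^\top Df\le(1-\kappa/2)n\}\,e^{\ip f{f'}^2/2n}\Big]\le(2/\kappa)^{1/2},$$
because $\ip f{f'}\sim\N(0,f^\top Df)$ given $f$. By Cauchy--Schwarz, the test accepts with probability $o(1)+O(\sqrt{\eta_n})=o(1)$.

The test runs in polynomial time, so this contradicts Conjecture \ref{conj}. As $\epsilon$ was arbitrary, the first claim follows.

\emph{Mean squared error.} Apply the first claim to $\hat S=\hat x\hat x^\top/\|\hat x\|^2$ and to $\hat S=\hat M/\|\hat M\|_F$, taking $\hat S=0$ when the estimate is zero. In the two cases,
$$\|\hat x-x\|^2\ge\|x\|^2-x^\top\hat Sx,\qquad\|\hat M-xx^\top\|_F^2\ge\|x\|^4-(x^\top\hat Sx)_+^2.$$
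Since $|x^\top\hat Sx|\le\|x\|^2\le B^2n$, taking expectations gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
For $\pi=\mathrm{Bern}(\rho)$ we have $m_\gamma(h)\le\frac\rho{1-\rho}e^{h-\gamma/2}$. Hence
$$q(\gamma)=\rho\,\E[m_\gamma(h)\mid X=1]\le\frac{\rho^2e^\gamma}{1-\rho}.$$
The hypothesis gives $\lambda^2q(1)<1$, so $\gamma_\alg\le1$ and $q_\alg\le e\rho^2/(1-\rho)$. Apply Theorem \ref{thm:main} with $\hat S=\hat x\hat x^\top/\|\hat x\|^2$, and use $\|x\|^2/n\to\rho$.
\end{proof}

\end{document}
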